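\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\II}{{\mathbb I}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\cE}{{\cal E}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cO}{{\cal O}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\title{ON THE LIMITS OF ``TESTIMATION'' AND THE BEST BASIS FOR THRESHOLDING IMAGES WITH EDGES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery, in Gaussian white noise, of an image that is $C^\alpha$ away from $C^\alpha$ edges, where $\alpha>1$. A ``testimator'' expands the data in an orthonormal basis and keeps or kills each coefficient according to an arbitrary multiple test. Over univariate Besov balls, wavelet testimators are known to be adaptively minimax. We prove that no basis does the same for images, and we find the best rate that a fixed basis can deliver. The minimax rate is $n^{-\alpha/(\alpha+1)}$, whereas the best rate of testimation is $n^{-\alpha/(\alpha+1)}(\log n)^{1/2}$ for $\alpha<2$, $n^{-2/3}(\log n)^{1/3}$ for $\alpha=2$, and $n^{-2/3}$ for every $\alpha>2$. Adaptation to $\alpha$ is impossible even up to logarithmic factors.

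These results follow from a solution of the underlying sparsity problem over all frames. For $C^2$ images, the optimal order of the energy outside the $N$ largest coefficients is $N^{-2}\log N$. Thus the curvelet bound $N^{-2}(\log N)^3$ can be improved, but no frame removes the logarithm. No frame improves on $N^{-2}$, even if all edges are lines or parabolas.
\end{abstract}

\section{Introduction}
Suppose that an unknown image $f$ is observed in the Gaussian white noise model
\begin{equation}\label{eq:model}
dY_n(x,y)=f(x,y)\,dx\,dy+\frac{\sigma}{\surd n}\,dW(x,y),\qquad (x,y)\in Q=[-1,1]^2,
\end{equation}
where $W$ is a Brownian sheet and $\sigma>0$ is known. We take $f$ to have H\"older smoothness $\alpha>1$ except along finitely many curves, which have the same smoothness. The minimax squared $L^2$-risk over such images is of order $n^{-\alpha/(\alpha+1)}$ (Korostelev \& Tsybakov, 1993).

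For functions of one variable there is a very successful recipe. One expands the data in a wavelet basis, tests which coefficients differ from zero, and discards the rest. Abramovich et al.\ (2010) proved that a Bayesian version of this ``testimation'' attains the minimax rates over a wide range of Besov balls, with no logarithmic loss and no knowledge of the smoothness. Related results for other rules are due to Donoho \& Johnstone (1994), Johnstone \& Silverman (2005), Zhang (2005) and Abramovich et al.\ (2006). All of this work rests on having one basis in which every function of interest is sparse (Donoho, 1993).

Wavelets are not such a basis for images with edges, and much effort has gone into finding a replacement. Let $T_N$ be the worst-case energy outside the $N$ largest coefficients. Hypercube embeddings show that $T_N$ cannot decay faster than $N^{-\alpha}$ (Donoho, 2001), which corresponds to the minimax rate. For $\alpha=2$, the curvelet frame of Cand\`es \& Donoho (2002, 2004) gives $T_N=O\{N^{-2}(\log N)^3\}$, and so do shearlets (Guo \& Labate, 2007; Kutyniok \& Lim, 2011). For $1<\alpha<2$, Grohs et al.\ (2016) obtained $O\{N^{-\alpha}(\log N)^{\alpha+1}\}$ with a frame that depends on $\alpha$. For $\alpha>2$, particular systems of curvelet type are known to be suboptimal (Sch\"afer, 2016; Imaizumi \& Fukumizu, 2022). Near-minimax adaptive estimators have been built by letting the data choose the representation (Donoho, 1999; Dossal et al., 2011).

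Three questions remain. Can some basis or frame remove the logarithms? Can one exploit smoothness beyond $\alpha=2$? Can a single one serve several values of $\alpha$, as wavelets do on the line? To the best of our knowledge, these have been open, because the only lower bound available for arbitrary systems was the hypercube bound.

In this paper we answer all three in the negative and determine the optimal orders, which are collected in Table~\ref{tab}. We first show that the risk of the best testimator in a given basis is governed by the ideal risk of that basis. We then bound the ideal risk from below for every frame, by an uncertainty principle that plays straight edges against curved or corrugated ones. Matching upper bounds are attained by curvelets that are shorter than usual by a power of the logarithm of the scale.

\begin{table}[h]
\caption{Best orders attainable by a fixed system.}\label{tab}
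\begin{center}
\begin{tabular}{llll}
 & $T_N$, over all frames & Risk of testimation & Minimax risk\\[3pt]
$1<\alpha<2$ & $N^{-\alpha}(\log N)^{(\alpha+1)/2}$ & $n^{-\alpha/(\alpha+1)}(\log n)^{1/2}$ & $n^{-\alpha/(\alpha+1)}$\\
$\alpha=2$ & $N^{-2}\log N$ & $n^{-2/3}(\log n)^{1/3}$ & $n^{-2/3}$\\
$\alpha>2$ & $N^{-2}$ & $n^{-2/3}$ & $n^{-\alpha/(\alpha+1)}$
\end{tabular}
\end{center}
\end{table}

\section{Testimation in the Gaussian sequence model}
\subsection{Testimators and shrinkage rules}
In an orthonormal basis $\Phi=(\phi_i)$ of $L^2(Q)$, the model (\ref{eq:model}) reads
\begin{equation}\label{eq:seq}
y_i=\theta_i+\ve z_i,\qquad \theta_i=\langle f,\phi_i\rangle,\qquad \ve=\sigma/\surd n,
\end{equation}
with independent $N(0,1)$ variables $z_i$. A {\em shrinkage rule} is an estimator $\hat\theta_i=x_iy_i$ in which each $x_i\in[0,1]$ is an arbitrary measurable function of all the data. It is a {\em testimator} if $x_i\in\{0,1\}$, so that $(x_i)$ is a multiple test of the hypotheses $\theta_i=0$. Hard and soft thresholding with data-driven thresholds, false discovery rate procedures, and block and tree thresholding are all shrinkage rules.

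The Bayesian maximum a posteriori testimator of Abramovich et al.\ (2007, 2010) acts on a given set of $N\ge2$ coordinates. It keeps the $k$ largest $|y_i|$, where $k$ minimizes $\sum_{i>k}y_{(i)}^2+P(k)$ and
$$
P(k)=2\ve^2(1+1/v)\log\left\{\binom Nk\pi(k)^{-1}(1+v)^{k/2}\right\}.
$$
We take a fixed variance ratio $v>0$ and a truncated geometric prior $\pi$ with a fixed parameter. The remaining coordinates are estimated by zero.

\subsection{Error bounds}
The ideal risk of Donoho \& Johnstone (1994) is
\begin{equation}\label{eq:ideal}
\rho(\theta,\ve)=\sum_i\min(\theta_i^2,\ve^2)=\min_{N\ge0}\Big\{N\ve^2+\sum_{i>N}\theta_{(i)}^2\Big\},
\end{equation}
where $|\theta|_{(1)}\ge|\theta|_{(2)}\ge\cdots$. The next proposition records three simple facts about it.

\begin{proposition}\label{prop}
Consider the model (\ref{eq:seq}).
\begin{enumerate}
\item Every shrinkage rule satisfies $E\|\hat\theta-\theta\|^2\ge0.15\,\rho(\theta,\ve)$.
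\item For every estimator $\tilde\theta$ there is a testimator $\hat\theta$ such that, for all $\theta$,
$$E\|\hat\theta-\theta\|^2\le2\rho(\theta,\ve)+8E\|\tilde\theta-\theta\|^2.$$
\item The maximum a posteriori testimator on a set $\Lambda$ of $N$ coordinates satisfies
$$E\|\hat\theta-\theta\|^2\le C\rho\{\theta,\ve(\log N)^{1/2}\}+C\ve^2+\sum_{i\notin\Lambda}\theta_i^2.$$
\end{enumerate}
\end{proposition}

All proofs are deferred to the Appendix. By the first statement, no pooling of information between coefficients can compensate for a large ideal risk. The problem is therefore to find the best basis.

\section{Testimation of images in the Gaussian white noise model}
\subsection{Image classes and frames}
Let $D$ be the unit disc. An {\em edge fragment} is a function that, after a rotation about the origin, has the form
$$
g(x,y)\,\II\{y<\gamma(x)\},\qquad \|g\|_{C^\alpha(\R^2)}\le M,\quad \|\gamma'\|_{C^{\alpha-1}(\R)}\le M,
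$$
with $g=0$ outside $D$. Here $C^s$ is the H\"older space; for integer $s$ its norm is the sum of the supremum norms of the derivatives of order at most $s$. Let $\cE^\alpha=\cE^\alpha(M)$ consist of all sums of at most $M$ fragments. By a partition of unity, this covers the usual cartoon images $f_0+f_1\II_B$, where $B$ has a $C^\alpha$ boundary.

Fix a non-zero $\chi\in C_c^\infty(-1/2,1/2)$ and put $f_\gamma(x,y)=\chi(x)\chi(y)\II\{y<\gamma(x)\}$. Our lower bounds use only functions of this form. The two-parameter family of straight edges is
$$
\cS=\{f_\gamma:\ \gamma(x)=\omega x+t,\ |\omega|\le2,\ t\in\R\}.
$$
We assume throughout that $M$ exceeds a constant depending on $\alpha$ and $\chi$. In particular, $\cS\subset\cE^\alpha$.

A real sequence $\Phi=(\phi_i)$ in $L^2(Q)$ is a {\em frame} if
$$
A_1\|f\|_2^2\le\sum_i\langle f,\phi_i\rangle^2\le A_2\|f\|_2^2,\qquad f\in L^2(Q),
$$
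for some $0<A_1\le A_2<\infty$. It is a Parseval frame if $A_1=A_2=1$. Orthonormal bases, biorthogonal Riesz bases, and restrictions to $Q$ of frames of $L^2(\R^2)$ are all frames. With $\theta(f)=(\langle f,\phi_i\rangle)$, define
$$
I_\alpha(\ve)=\sup_{f\in\cE^\alpha}\rho\{\theta(f),\ve\},\qquad I_0(\ve)=\sup_{f\in\cS}\rho\{\theta(f),\ve\}.
$$
Finally, set
$$
a=\min(\alpha,2),\qquad r=\frac a{a+1},\qquad
\nu=\begin{cases}1/2,&1<\alpha<2,\\ 1/3,&\alpha=2,\\ 0,&\alpha>2.\end{cases}
$$

\subsection{Bases that may depend on the noise level}
The first theorem concerns a single noise level, so the frame may be tuned to it.

\begin{theorem}\label{th:one}
Let $\alpha>1$ and $0<\ve\le1/2$.
\begin{enumerate}
\item Every frame satisfies
\begin{equation}\label{eq:trade}
I_\alpha(\ve)^{1+2/a}\,I_0(\ve)\ge c\,\ve^4,\qquad\mbox{and hence}\qquad I_\alpha(\ve)\ge c\,\ve^{2r},
\end{equation}
where $c>0$ depends only on $\alpha$, $\chi$, $A_1$ and $A_2$. For $\alpha\ge2$, this remains true if $\cE^\alpha$ is replaced by the union of $\cS$ and the parabolic edges $f_\gamma$, $\gamma(x)=x^2/2+\omega x+t$, $|\omega|\le1$.
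\item There is an orthonormal basis, depending on $\alpha$ and $\ve$, for which $I_\alpha(\ve)\le C\ve^{2r}$, where $C$ depends only on $\alpha$ and $M$.
\end{enumerate}
\end{theorem}

The reason for (\ref{eq:trade}) is as follows. Straight strips of width $\delta$ span the image frequencies of size $1/\delta$ in a cone of directions, as in the theory of ridgelets (Donoho, 2000). So do strips bent along a fixed parabola, and so do corrugated strips. The straight family is incoherent with each of the other two, so no $\phi_i$ can be concentrated on few members of both. This is an uncertainty principle in the manner of Donoho \& Stark (1989) and Elad \& Bruckstein (2002), applied to the elements of the unknown frame instead of to the signal.

\subsection{Fixed bases}
A frame that must serve all noise levels pays an additional price when $\alpha\le2$.

\begin{theorem}\label{th:two}
Let $\alpha>1$.
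\begin{enumerate}
\item Every frame satisfies
$$
\limsup_{\ve\to0}\frac{I_\alpha(\ve)}{\ve^{2r}\{\log(1/\ve)\}^\nu}>0.
$$
\item There are a Parseval frame of curvelet type and an orthonormal basis, depending only on $\alpha$, for which
$I_\alpha(\ve)\le C\ve^{2r}\{\log(1/\ve)\}^\nu$ for all $0<\ve\le1/2$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $T_N=\sup_{f\in\cE^\alpha}\sum_{i>N}\theta(f)_{(i)}^2$. The systems in the second part of Theorem \ref{th:two} satisfy
$$
T_N=O\{N^{-a}(\log N)^{\nu(a+1)}\},
$$
and for no frame can $O$ be replaced by $o$.
\end{corollary}

At level $j$, the elements of the optimal frame have width $2^{-j}$ and length of order $2^{-j/a}j^{-\nu/r}$. For $C^2$ images, the parabolic scaling law thus becomes
$$
\mbox{length}^2\asymp\frac{\mbox{width}}{\log(1/\mbox{width})}.
$$
The logarithm arises because one edge can carry corrugations of many wavelengths, each of which produces significant coefficients at a different level. Shorter elements reduce this effect but represent straight edges less economically. The exponent $\nu$ balances the two costs.

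\subsection{Convergence rates of testimators}
For an estimator $\hat f_n$ in (\ref{eq:model}), write $R_n({\cal F})=\sup_{f\in\cal F}E\|\hat f_n-f\|_2^2$.

\begin{theorem}\label{th:three}
Let $\alpha>1$ and $\psi_n=n^{-r}(\log n)^\nu$.
\begin{enumerate}
\item For every fixed orthonormal basis and every sequence of shrinkage rules in it,
$\limsup_{n\to\infty}R_n(\cE^\alpha)/\psi_n>0$.
\item There is a fixed orthonormal basis in which some testimator has $R_n(\cE^\alpha)=O(\psi_n)$. In the same basis, the maximum a posteriori testimator on a suitable set of $n^{O(1)}$ coordinates has $R_n(\cE^\alpha)=O\{\psi_n(\log n)^r\}$.
\item Even if the orthonormal basis depends on $n$, every shrinkage rule satisfies, for large $n$,
$$
R_n(\cE^\alpha)^{1+2/a}\,R_n(\cS)\ge c\,n^{-2}.
$$
\end{enumerate}
\end{theorem}

By the first statement, there is no $\alpha>1$ for which shrinkage in a fixed basis is minimax. By the third, a rule with risk $n^{-r+o(1)}$ over $\cE^\alpha$ has risk at least $n^{-r-o(1)}$ already over straight edges. Its rate exponent therefore improves on no smoother class, in contrast with the adaptivity of wavelet testimators on the line.

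We point out the scope of these results. The logarithmic lower bounds hold along a sequence of noise levels. For a redundant frame, Theorems \ref{th:one} and \ref{th:two} concern the coefficients $\langle f,\phi_i\rangle$. They do not restrict arbitrary sparse linear combinations of frame elements, nor bases chosen from the data. The optimal Parseval frame is explicit, but the orthonormal basis is obtained from it by an abstract dilation. This basis and the testimator attaining $\psi_n$ serve to show that the lower bound is sharp, and are not proposed for computation.

\section{Appendix}
The letters $c$ and $C$ stand for positive constants that may change from line to line, and $\asymp$ means equality up to such constants. We often use that $\min\{(x+y)^2,\ve^2\}\le2\min(x^2,\ve^2)+2\min(y^2,\ve^2)$, and that
$$
\Psi_\ve(x)=\ve\min(|x|,\ve)
$$
is subadditive in $x$.

\subsection{Proof of Proposition \ref{prop}}
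Suppose that $\theta_i\ge0$; the other case is symmetric. On the event $z_i\le-1$, which has probability above $0.15$, we have $\hat\theta_i\le\max(0,\theta_i-\ve)$. The error is then at least $\min(\theta_i,\ve)$, which gives the first statement.

For the second, let $\hat\theta_i$ be whichever of $0$ and $y_i$ is nearer to $\tilde\theta_i$. Then $|\hat\theta_i-\theta_i|\le2|\tilde\theta_i-\theta_i|+\min(|\theta_i|,\ve|z_i|)$. Square, take expectations and sum.

For the third, Corollary 1 of Abramovich et al.\ (2007), which rests on Birg\'e \& Massart (2001), bounds the risk on $\Lambda$ by $C\min_k\{\sum_{i>k}\theta_{(i)}^2+P(k)\}+C\ve^2$. Here the ordering is within $\Lambda$ and $C$ depends only on $v$. For our prior, $P(k)\le C\ve^2(1+k\log N)$, and (\ref{eq:ideal}) completes the proof.

\subsection{An uncertainty principle for edges}
Fix a frame. For a function $\gamma$, let $\theta_i(\gamma)$ be the function of $(\omega,t)$ given by
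$$
\theta_i(\gamma)(\omega,t)=\langle f_{\gamma+\omega x+t},\phi_i\rangle.
$$
Let $\Omega=[-1,1]\times\R$ and $\Omega_0=[-1,1]\times[-3,3]$, with Lebesgue measure.

\begin{lemma}\label{lem:up}
There are $c_0,c\in(0,1)$, depending only on $\chi$, $A_1$ and $A_2$, with the following property. Let $\lambda\ge1/c_0$ and let $\ve_0>0$ satisfy $I_0(\ve_0)\le c_0/\lambda$. Suppose that $\gamma_+$, $\gamma_-$ and the numbers $w,\kappa>0$ satisfy, on $[-1/2,1/2]$, one of the conditions
\begin{enumerate}
\item[(a)] $\gamma_-=x^2/2$, $\ \gamma_+=\gamma_-+w$, $\ w=1/\lambda$, $\ \kappa=\lambda^{1/2}$;
\item[(b)] $1\le\kappa\le\lambda$, $\ |\gamma_\pm|\le c_0/\lambda$, $\ |\gamma_+-\gamma_-|\le40w$, $\ \|\gamma_+-\gamma_--2w\cos\kappa x\|_2\le c_0w$.
\end{enumerate}
Put $X_i=\theta_i(\gamma_+)-\theta_i(\gamma_-)$ and let $\tau>0$ satisfy
\begin{equation}\label{eq:tau}
\tau^2\ge\frac{w^2\lambda}{\kappa^2}\,\frac{I_0(\ve_0)}{\ve_0^2}.
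\end{equation}
Then there are $m_i\in[0,1]$ such that
\begin{equation}\label{eq:up}
\sum_im_i\ge c\lambda^2,\qquad \int_{\Omega_0}\min(X_i^2,\tau^2m_i)\ge c\,\frac{w^2}{\lambda}\,m_i\quad\mbox{for all } i.
\end{equation}
\end{lemma}

{\sc Proof of Lemma \ref{lem:up}}. In this proof a hat denotes the Fourier transform in $t$ only, with dual variable $\eta$. Norms and inner products of functions of $(\omega,t)$ are taken over $\Omega$ unless stated otherwise.

\medskip\noindent
Step 1. Two Plancherel relations. Let $u_i(x,\eta)=\int\chi(x)\chi(y)\phi_i(x,y)e^{-{\rm i}\eta y}dy$. For a symbol $p(x,\eta)$, define the function $G_i[p]$ of $(\omega,t)$ by
$$
\widehat{G_i[p]}(\omega,\eta)=\int p(x,\eta)u_i(x,\eta)e^{{\rm i}\eta\omega x}dx .
$$
Plancherel's theorem in $t$ and in $\omega$, together with $\|\phi_i\|_2^2\le A_2$, gives
\begin{equation}\label{eq:P1}
\|G_i[p]\|_{L^2(\R^2)}^2=\iint\frac{|p|^2|u_i|^2}{|\eta|}\,dx\,d\eta\le C\sup_{|x|\le1/2,\ \eta}\frac{|p(x,\eta)|^2}{|\eta|}.
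\end{equation}
For fixed $(\omega,\eta)$, the numbers $\widehat{G_i[p]}(\omega,\eta)$ are the frame coefficients of the function $\chi(x)\chi(y)p(x,\eta)e^{{\rm i}\eta(\omega x-y)}$. Hence
\begin{equation}\label{eq:P2}
\sum_i\|G_i[p]\|_2^2\asymp\iint|p(x,\eta)|^2\chi(x)^2\,dx\,d\eta .
\end{equation}

We have $X_i=G_i[p]$ for $p=\int_{\gamma_-(x)}^{\gamma_+(x)}e^{{\rm i}\eta y}dy$, and $|p|\le40w$. Let $\Pi$ be the orthogonal projection onto the frequencies $\eta\in[\lambda,2\lambda]$. Let $e_i$ be the squared norm of the part of $X_i$ with $|\eta|<\lambda$. By (\ref{eq:P1}) and (\ref{eq:P2}),
\begin{equation}\label{eq:X}
\|\Pi X_i\|_2^2\le Cw^2/\lambda,\qquad \|X_i\|_2^2\le Cw^2/\lambda+e_i,\qquad \sum_ie_i\le Cw^2\lambda .
\end{equation}

\medskip\noindent
Step 2. Synthesis from straight strips. Let $S_i=\theta_i(1/\lambda)-\theta_i(0)$ be the coefficients of straight strips. Then $S_i=G_i[p_0]$ with $p_0(\eta)=\int_0^{1/\lambda}e^{{\rm i}\eta y}dy$, and $|p_0|\asymp1/\lambda$ on $[\lambda,2\lambda]$. Define an operator ${\cal K}$ by $\widehat{{\cal K}S}=0$ for $\eta\notin[\lambda,2\lambda]$, and otherwise by
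\begin{align*}
\widehat{{\cal K}S}(\omega,\eta)&=e^{{\rm i}\pi/4}\Big(\frac{\eta}{2\pi}\Big)^{1/2}\int_{-1}^1\hat S(\omega+s,\eta)e^{-{\rm i}\eta s^2/2}ds&&\mbox{in case (a)},\\
\widehat{{\cal K}S}(\omega,\eta)&=\frac{w}{p_0(\eta)}\big\{\hat S(\omega+\kappa/\eta,\eta)+\hat S(\omega-\kappa/\eta,\eta)\big\}&&\mbox{in case (b)}.
\end{align*}
On $\Omega$, the function ${\cal K}S$ depends only on the values of $S$ for $|\omega|\le2$. In both cases,
\begin{equation}\label{eq:K}
\|{\cal K}S\|_2\le Cw\lambda\|S\|_{L^2(\R^2)},\qquad \|{\cal K}S\|_\infty\le C\,\frac{w\lambda^3}{\kappa}\|S\|_{L^1(\R^2)}.
\end{equation}
The first bound is clear in case (b). In case (a) it holds because, for each $\eta$, ${\cal K}$ is a convolution in $\omega$ whose multiplier is an incomplete Fresnel integral, and these are uniformly bounded. For the second, integrate $|\widehat{{\cal K}S}|$ over $\eta$ and use $|\hat S(\omega,\eta)|\le\int|S(\omega,t)|dt$. In case (a) this gives the factor $\lambda^{3/2}=w\lambda^3/\kappa$. In case (b), substitute $s=\kappa/\eta$, so that $|d\eta|\le4\lambda^2\kappa^{-1}|ds|$.

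Next, ${\cal K}S_i=G_i[p_*]$, where $p_*$ vanishes for $\eta\notin[\lambda,2\lambda]$. For $\eta$ in this interval and $|x|\le1/2$, in case (a),
$$
p_*=p_0e^{{\rm i}\eta x^2/2}\,e^{{\rm i}\pi/4}\Big(\frac{\eta}{2\pi}\Big)^{1/2}\int_{-1}^1e^{-{\rm i}\eta(s-x)^2/2}ds=p\,\{1+O(\lambda^{-1/2})\}.
$$
In case (b), $p_*=2w\cos\kappa x$, while $|p-(\gamma_+-\gamma_-)|\le80c_0w$. In either case (\ref{eq:P2}) yields, for small $c_0$,
\begin{equation}\label{eq:approx}
\sum_i\|{\cal K}S_i\|_2^2\asymp w^2\lambda,\qquad \sum_i\|\Pi X_i-{\cal K}S_i\|_2^2\le Cc_0w^2\lambda .
\end{equation}

\medskip\noindent
Step 3. Use of the sparsity of straight edges. For $|\omega|\le2$, the functions $S_i$ vanish unless $|t|\le3$. They satisfy $\sum_iS_i^2\le C/\lambda$ and $\sum_i\min(S_i^2,\ve_0^2)\le4I_0(\ve_0)$ pointwise. Put
$$
S_i'=S_i\,\II(|S_i|>\ve_0,\ |\omega|\le2),\qquad v_i={\cal K}S_i'.
$$
At each point at most $4I_0(\ve_0)/\ve_0^2$ of the $S_i'$ are non-zero. By the Cauchy--Schwarz inequality, $\sum_i|S_i'|\le C\{I_0(\ve_0)/(\lambda\ve_0^2)\}^{1/2}$. It follows from (\ref{eq:K}) and (\ref{eq:tau}) that
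$$
\sum_i\|v_i\|_\infty\le C\lambda^2\tau,\qquad \sum_i\|{\cal K}S_i-v_i\|_2^2\le Cw^2\lambda^2I_0(\ve_0)\le Cc_0w^2\lambda .
$$
Let $d_i=|\langle X_i,v_i\rangle|=|\langle\Pi X_i,v_i\rangle|$. We now fix $c_0$ so small that the last bound and (\ref{eq:approx}) imply
$$
\sum_id_i\ge cw^2\lambda,\qquad \sum_i\|v_i\|_2^2\le Cw^2\lambda .
$$

\medskip\noindent
Step 4. The bound for one frame element. Call $i$ good if $d_i>0$ and
$$
\|v_i\|_2^2+e_i+\frac{w^2}{\lambda\tau}\|v_i\|_\infty\le C_1d_i .
$$
The left-hand sides sum to at most $Cw^2\lambda$. For a large constant $C_1$, the good indices therefore carry at least half of $\sum_id_i$.

For good $i$, we have $d_i^2\le\|\Pi X_i\|_2^2\,C_1d_i$, so (\ref{eq:X}) gives $d_i\le C_2w^2/\lambda$. Put $m_i=d_i\lambda/(C_2w^2)$ for good $i$, and $m_i=0$ otherwise. Then $m_i\le1$ and $\sum_im_i\ge c\lambda^2$. Moreover, for good $i$,
$$
\|X_i\|_2^2\le Cw^2/\lambda,\qquad \|v_i\|_2^2\le Cd_i,\qquad \|v_i\|_\infty\le C\tau m_i .
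$$
Splitting $\langle X_i,v_i\rangle$ over $H=\{X_i^2>\tau^2m_i\}\subset\Omega$ and its complement, we get
$$
d_i\le\|X_i\II_{H^c}\|_2\|v_i\|_2+|H|^{1/2}\|X_i\|_2\|v_i\|_\infty
\le Cd_i^{1/2}\big\{\|X_i\II_{H^c}\|_2+(\tau^2m_i|H|)^{1/2}\big\}.
$$
Hence $d_i\le C\int_\Omega\min(X_i^2,\tau^2m_i)$. Since $X_i$ vanishes on $\Omega\setminus\Omega_0$, Lemma \ref{lem:up} follows.

\subsection{Proof of the lower bound in Theorem \ref{th:one}}
Put $\lambda=c_1/I_\alpha(\ve)$, with a constant $c_1\le c_0$ to be chosen. If $\lambda<1/c_0$, then $I_\alpha(\ve)\ge c_0c_1$. In that case (\ref{eq:trade}) follows from $\rho(\theta,\ve)\ge\min(\|\theta\|^2,\ve^2)$, which gives $I_0(\ve)\ge c\ve^2$.

Otherwise apply Lemma \ref{lem:up} with $\ve_0=\ve$ and with equality in (\ref{eq:tau}). For $\alpha\ge2$ use case (a). For $\alpha<2$ use case (b), with
$$
w=c_0/\lambda,\qquad \kappa=\lambda^{1/\alpha},\qquad \gamma_\pm=\pm w\cos\kappa x ;
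$$
these functions are bounded in $C^\alpha$. In both cases $\tau^2\asymp\lambda^{-1-2/a}I_0(\ve)/\ve^2$. Summing (\ref{eq:up}) over $i$ gives
$$
I_\alpha(\tau)\ge c/\lambda=(c/c_1)I_\alpha(\ve),
$$
with $c$ independent of $c_1$. Take $c_1<c$. Since $I_\alpha$ is non-decreasing, $\tau>\ve$, which is the first inequality in (\ref{eq:trade}). The second follows from $I_0\le I_\alpha$. In case (a) only straight and parabolic edges were used.

\subsection{Proof of the lower bound in Theorem \ref{th:two}}
The case $\alpha>2$ is covered by Theorem \ref{th:one}. Let $1<\alpha\le2$, and suppose that
\begin{equation}\label{eq:hyp}
I_\alpha(\ve)\le A\ve^{2r}\{\log(1/\ve)\}^\nu
\end{equation}
for some $A>0$ and all small $\ve$. We show that $A\ge c$. Below, $J$ is a sufficiently large integer, and constants depend on neither $A$ nor $J$.

Let $j_0=\lceil3\alpha J/(\alpha-1)\rceil$. For $j_0\le j<j_0+J$ put
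$$
\kappa_j=3^j,\qquad \mu=\kappa_{j_0}^{1-2\alpha},\qquad \lambda_j=\mu\kappa_j^{2\alpha},\qquad w_j=b\kappa_j^{-\alpha}.
$$
Here $b=1$ if $\alpha<2$, and $b=c_2J^{-1/2}$ with a small $c_2\le1$ if $\alpha=2$. Note that $\kappa_j\le\lambda_j$ and $w_j^2\lambda_j=b^2\mu$.

\medskip\noindent
Step 1. Edges with many corrugations. Let $\vs=(\vs_j)\in\{-1,1\}^J$. For $\alpha<2$, put $\gamma_\vs=\sum_j\vs_jw_j\cos\kappa_jx$. This Weierstrass sum is bounded in $C^\alpha$.

For $\alpha=2$ we use a complex Riesz product, as in Salem \& Zygmund (1947). Let $\gamma_\vs$ be the trigonometric polynomial with zero mean such that
$$
-\gamma_\vs''={\rm Im}\prod_j(1+{\rm i}\,\vs_jb\cos\kappa_jx).
$$
The right-hand side is bounded by $(1+b^2)^{J/2}\le e^{1/2}$, and its frequencies have modulus at least $\kappa_{j_0}/2$. Recall Bohr's inequality: $\|u\|_\infty\le\pi\|u'\|_\infty/(2K)$ if all frequencies of $u$ have modulus at least $K$. It shows that $\gamma_\vs$ is bounded in $C^2$.

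In both cases $\|\gamma_\vs\|_\infty\le C\kappa_{j_0}^{-\alpha}$, so that
$$
\lambda_j\|\gamma_\vs\|_\infty\le C3^{(1-\alpha)j_0+2\alpha J}\le C3^{-\alpha J}\le c_0 .
$$

Let $\gamma_\pm$ correspond to two sign vectors that differ only in having $\vs_j=\pm1$. We claim that they satisfy condition (b) of Lemma \ref{lem:up} with $(\lambda_j,w_j,\kappa_j)$. For $\alpha<2$ this is now clear. For $\alpha=2$,
$$
-(\gamma_+-\gamma_-)''=2b\cos(\kappa_jx)\,{\rm Re}\,P_j,\qquad P_j=\prod_{l\ne j}(1+{\rm i}\,\vs_lb\cos\kappa_lx).
$$
All frequencies of this function have modulus at least $\kappa_j/2$. Bohr's inequality gives $|\gamma_+-\gamma_-|\le2\pi^2e^{1/2}w_j\le40w_j$. The mean of $|P_j-1|^2$ over a period is $(1+b^2/2)^{J-1}-1\le c_2^2$. Parseval's identity then gives $\|\gamma_+-\gamma_--2w_j\cos\kappa_jx\|_2\le Cc_2w_j$, and the claim holds for small $c_2$.

\medskip\noindent
Step 2. A common threshold. Put $B=C_3AJ^\nu$ and define $\ve_j$ by $\ve_j^{2r}=c_0/(B\lambda_j)$. For large $J$ we have $\log(1/\ve_j)\asymp J$. With a suitable constant $C_3$, (\ref{eq:hyp}) therefore gives $I_0(\ve_j)\le c_0/\lambda_j$. The right-hand side of (\ref{eq:tau}), with $\ve_0=\ve_j$, is then at most
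$$
Cb^2\kappa_j^{-2\alpha-2}(B\lambda_j)^{1/r}=Cb^2(B\mu)^{1/r}=:\tau^2,
$$
which does not depend on $j$. Let $\vs^j$ be $\vs$ with the $j$th sign reversed. Let $m_{ij}(\vs)$ be the numbers that Lemma \ref{lem:up} provides for the pair $\vs,\vs^j$.

\medskip\noindent
Step 3. The $J$ contributions add up. This needs an argument, because one frame element may be active at several frequencies. Put
$$
F_i(\vs)=\frac1{b^2\mu}\int_{\Omega_0}\Psi_\tau\{\theta_i(\gamma_\vs)\}.
$$
For $m\le1$ we have $\min(x^2,\tau^2m)\le m^{1/2}\Psi_\tau(x)$. Thus (\ref{eq:up}) and subadditivity give
$$
m_{ij}(\vs)^{1/2}\lambda_j^{-2}\le C\{F_i(\vs)+F_i(\vs^j)\}.
$$
Together with $m_{ij}(\vs)\le1$, this implies
$$
m_{ij}(\vs)\lambda_j^{-2}\le C\min\{\lambda_j^{-2},\lambda_j^2F_i(\vs)^2\}+C\min\{\lambda_j^{-2},\lambda_j^2F_i(\vs^j)^2\}.
$$
The two terms on the right have the same average over $\vs$. As $(\lambda_j)$ is a geometric sequence, $\sum_j\min(\lambda_j^{-2},\lambda_j^2F^2)\le CF$ for every $F\ge0$. Averaging over $\vs$ and summing over $j$ and $i$, we obtain
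\begin{equation}\label{eq:J}
J\le C\max_\vs\sum_iF_i(\vs).
\end{equation}

On the other hand, $\Psi_\tau(x)\le2\sum_{k\ge0}2^k\min(x^2,4^{-k}\tau^2)$. Since $2r>1$ and $\log(1/\tau)\asymp J$, the bound (\ref{eq:hyp}) yields
$$
\sum_iF_i(\vs)\le\frac C{b^2\mu}\sum_{k\ge0}2^kI_\alpha(2^{-k}\tau)\le\frac{CB\tau^{2r}}{b^2\mu}\le CA^2J^{2\nu}b^{2r-2}.
$$
For $\alpha<2$, $J^{2\nu}b^{2r-2}=J$. For $\alpha=2$, it is of order $J^{2/3}J^{1/3}=J$. Comparison with (\ref{eq:J}) gives $A\ge c$, as required.

\subsection{Proof of the upper bounds in Theorems \ref{th:one} and \ref{th:two}}
The construction of the frame and the localization of the edge follow Cand\`es \& Donoho (2004) and Grohs et al.\ (2016). The gain comes from a different choice of lengths, and from treating the tangent line separately from the deviation of the edge from it.

\medskip\noindent
Step 1. The frame. Let $\beta=(a-1)/8$, and let $J\ge1$ be an integer with $2^{-J}\asymp\ve^{2r}$. For $j\ge1$ put
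$$
L_j=j^{\nu/r}\quad\mbox{for Theorem \ref{th:two}},\qquad
L_j=2^{\beta\min\{j,(J-j)_+\}}\quad\mbox{for Theorem \ref{th:one}}.
$$
Let $\delta_j=2^{-j}$, and let $\ell_j\ge4\delta_j$ be a power of two with $\ell_j\asymp\delta_j^{1/a}/L_j$. Then $\ell_j^a\le C\delta_j$, and $\delta_j/\ell_j\le C\delta_j^{\,c}$ because $\beta<1-1/a$. We drop the index $j$ when it is fixed.

Choose smooth $W$ and $V$, supported in $[1/2,2]$ and $[-1,1]$, such that $\sum_{j\in\mathbb Z}W(2^{-j}s)^2=1$ for $s>0$ and $\sum_{o\in\mathbb Z}V(s-o)^2=1$. Define the even windows
$$
U_{j,o}(\xi)=W(\delta|\xi|)\,V\Big(\frac{\ell\arg\xi}{\pi\delta}-o\Big),\qquad o=1,\ldots,\ell/\delta,
$$
where the argument of $V$ is taken modulo $\ell/\delta$. Add a smooth low-frequency window so that the squares of all windows sum to one. In suitably rotated coordinates, $U_{j,o}$ is supported inside the rectangle $|\xi_1|<8/\ell$, $|\xi_2|<8/\delta$, and
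\begin{equation}\label{eq:window}
|\partial_1^{m_1}\partial_2^{m_2}U_{j,o}|\le C_m\ell^{m_1}\delta^{m_2}.
\end{equation}
Multiply each window by the orthonormal exponential basis of its rectangle and apply the unitary inverse Fourier transform. The result is a real Parseval frame of $L^2(\R^2)$. The elements of level $j$ and orientation $o$ are centred on a lattice with steps of order $\ell$ along their long axis and $\delta$ along their short axis.

The coefficient map is an isometry from $L^2(D)$ into $l_2$, and its range has infinite codimension. It therefore extends to a unitary map from $L^2(Q)=L^2(D)\oplus L^2(Q\setminus D)$ onto $l_2$; this is Naimark's dilation. We obtain an orthonormal basis of $L^2(Q)$ in which every $f\in\cE^\alpha$ has the same coefficients as in the frame.

It suffices to bound the ideal risk of one fragment $f=g\II_B$, $B=\{y<\gamma(x)\}$. Since $\|f(\cdot+u)-f\|_2^2\le C|u|$, the levels above any $j$ have total energy $O(2^{-j})$. Thus the levels $j>J$ contribute $O(\ve^{2r})$.

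\medskip\noindent
Step 2. Blocks. Call a sequence an $(N,E)$-block if
$$
\sum_i|\theta_i|^q\le CE^{q/2}N^{1-q/2},\qquad q\in\{1/2,1\}.
$$
By H\"older's inequality, a sum of $(N_k,E_k)$-blocks is a $(\sum N_k,\sum E_k)$-block with the same $C$.

\begin{lemma}\label{lem:block}
Fix a level, a set $\cO$ of orientations, a number $K\ge1$, an origin, and linear functions $s_1,s_2$ on the plane. For $o\in\cO$, let $u_1,u_2$ be the coordinates along the long and short axes. Suppose that $u_1/\ell$ and $u_2/(K\delta)$ are linear combinations of $s_1,s_2$ with bounded coefficients. Let $F\in L^2$ have compact support and satisfy
$$
\int_{\bigcup_{o\in\cO}{\rm supp}\,U_{j,o}}\big|(s_1^{m_1}s_2^{m_2}F)^{\wedge}\big|^2\le CE,\qquad m_1+m_2\le4 .
$$
Then the coefficients of $F$ at this level with orientations in $\cO$ form a $(K|\cO|,E)$-block. The same holds for any windows that have the same supports and satisfy (\ref{eq:window}).
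\end{lemma}

{\sc Proof of Lemma \ref{lem:block}}. The coefficients with orientation $o$ are the Fourier coefficients of $U_{j,o}\hat F$ on its rectangle. Apply up to four of the derivatives $\ell^{-1}\partial_1$ and $(K\delta)^{-1}\partial_2$ to this function. Leibniz's rule, (\ref{eq:window}), Parseval's identity and the bounded overlap of the windows give
$$
\sum_i\varpi_i^2\theta_i^2\le CE,\qquad \varpi_i=\{1+|u_1|/\ell+|u_2|/(K\delta)\}^4,
$$
where $(u_1,u_2)$ is the centre of $\phi_i$. Also $\sum_i\varpi_i^{-2}\le\sum_i\varpi_i^{-2/3}\le CK|\cO|$. H\"older's inequality now proves the lemma.

\medskip\noindent
Step 3. Decomposition of one level. We show that the coefficients of $f$ at level $j$ are a sum of blocks with the following parameters, where $K$ runs over the powers of two with $1\le K\le\ell/\delta$:
\begin{equation}\label{eq:blocks}
\begin{array}{llll}
{\rm(i)}&(\delta^{-2},\ \delta^{2a}),\qquad&{\rm(iii)}&(K^2/\ell,\ \delta K^{-10}),\\[3pt]
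{\rm(ii)}&(\ell\delta^{-2},\ \delta\ell^{2a}),\qquad&{\rm(iv)}&(K^2/\ell,\ \delta^{-1}(\ell/K)^{2a}b_{j,K}).
\end{array}
\end{equation}
Here $b_{j,K}\le C$ always. If $\alpha\ge2$, then, writing $\ell/K=2^{-k}$, we may take
\begin{equation}\label{eq:b}
b_{j,K}=K^{-2}+\Delta_k,\qquad \sum_k\Delta_k\le C,
\end{equation}
with a sequence $(\Delta_k)$ that does not depend on $j$. If $\alpha>2$, then in addition $\Delta_k\le C2^{-ck}$.

{\em The rough part of $g$.} Let $\varphi$ be a smooth even probability density supported in $D$, and let $\varphi_h$ be its dilation to scale $h$. Put $g_\ell=\varphi_\ell*g$ and $F=(g-g_\ell)\II_B$. The function $F-\varphi_\delta*F$ is $O(\ell^a)$ within distance $\delta$ of the edge and $O(\delta^a)$ elsewhere. Its coefficients for the windows $U_{j,o}/\{1-\hat\varphi(\delta\xi)\}$, where $\hat\varphi(0)=1$, equal those of $F$ for the windows $U_{j,o}$. The modified windows satisfy (\ref{eq:window}).

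Cut each of the two parts of $F-\varphi_\delta*F$ into pieces supported in squares of side $\ell$. Apply Lemma \ref{lem:block} to each piece, with all orientations, $K=\ell/\delta$, and $s_1,s_2$ equal to the local coordinates divided by $\ell$. A piece gives a block with $N=(\ell/\delta)^2$ and $E$ equal to its squared norm. The $O(\ell^{-2})$ pieces of the part away from the edge sum to (i). The $O(\ell^{-1})$ pieces of the part near it sum to (ii).

{\em Localization of the edge.} By a smooth partition of unity, write $g_\ell$ as a sum of $O(\ell^{-2})$ functions $G$, each supported in a square of side $O(\ell)$, with $|\partial^mG|\le C_m\ell^{-|m|}$. If the square misses the edge, then $G\II_B$ is smooth. The previous application of Lemma \ref{lem:block} then holds with $E=C_m\ell^2(\delta/\ell)^m$ for every $m$. For large $m$ this is $O(\ell^2\delta^{2a})$, so these pieces also sum to a block of type (i).

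For each of the remaining $O(\ell^{-1})$ squares, take an edge point in it as origin, and let $x_0$ be its abscissa. Shear the coordinates so that the tangent at this point is $y=0$. The edge becomes $y=\tilde\gamma(x)$, with $\tilde\gamma(0)=\tilde\gamma'(0)=0$. Let $(\zeta,\eta)$ be the dual variables, and take $s_1=x/\ell$, $s_2=y/\delta$. Write
$$
G\II_B=F^0+F^1,\qquad F^0=G\,\II(y<0).
$$
For a large constant $C_4$, let $\cO_1$ contain the orientations whose long axis makes an angle at most $C_4\delta/\ell$ with the tangent. For $K\ge2$, let $\cO_K$ contain those whose angle lies in $(C_4K\delta/(2\ell),C_4K\delta/\ell]$. Then $|\cO_K|\le CK$, and the condition of Lemma \ref{lem:block} on $s_1,s_2$ holds. On the supports of the windows in $\cO_K$,
$$
|\zeta|+|\eta|\asymp1/\delta,\qquad 1+\ell|\zeta|\asymp K,\qquad\mbox{and}\quad \ell|\zeta|\asymp K\ \mbox{ if } K\ge2 .
$$

{\em The tangent part.} Integrate by parts $m_2+1$ times in $y$ and $m$ times in $x$. This gives
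$$
|(s_1^{m_1}s_2^{m_2}F^0)^\wedge|\le C_m\ell^2(\ell/\delta)^{m_2}(1+\ell|\eta|)^{-m_2-1}(1+\ell|\zeta|)^{-m}.
$$
On the above supports, $(1+\ell|\eta|)(1+\ell|\zeta|)\ge c\ell/\delta$. For large $m$ the bound is therefore $O(\ell\delta K^{-6})$. The supports have area $O\{K/(\ell\delta)\}$, so $F^0$ gives a $(K^2,\ell\delta K^{-10})$-block. Summing over the squares yields (iii).

{\em The deviation from the tangent.} For fixed $|\eta|\le C/\delta$, the transform $(s_1^{m_1}s_2^{m_2}F^1)^\wedge$ is the Fourier transform in $x$ of
$$
H(x)=\int_0^{\tilde\gamma(x)}s_1^{m_1}s_2^{m_2}G(x,y)e^{-{\rm i}\eta y}dy=\ell^a\,{\cal H}\{x/\ell,\Gamma(x/\ell)\},
$$
where $\Gamma(u)=\ell^{-a}\tilde\gamma(\ell u)$. The function $H$ vanishes for $|x|>C\ell$, and $\Gamma$ is bounded in $C^a[-C,C]$. Because $\ell^a\le C\delta$, all derivatives of ${\cal H}$ are uniformly bounded on bounded sets.

Put $h=\ell/K$. It follows that $|H|\le C\ell^a$, and that second differences of $H$ with step $O(h)$ are $O(h^a)$. By Plancherel's theorem, the integral of $|\hat H|^2$ over the relevant $\zeta$ is $O(\ell h^{2a})$. Integrating over $\eta$ and summing over the squares yields (iv) with $b_{j,K}=1$.

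Now let $\alpha\ge2$ and $K\ge2$. The chain rule gives
$$
H''(x)=B_1(x)\gamma''(x_0+x)+B_2(x),
$$
where $B_1,B_2$ are bounded, have Lipschitz constants $O(1/\ell)$, and vanish for $|x|>C\ell$. Let $\psi$ be a fixed Haar function, narrow enough that $|\hat\psi(h\zeta)|\ge c$ for the relevant $\zeta$, and put $\psi_h=h^{-1}\psi(\cdot/h)$. Since $\psi$ has zero mean,
$$
(\psi_h*H'')(x)=B_1(x)(\psi_h*\gamma'')(x_0+x)+O(1/K),
$$
and the left-hand side vanishes for $|x|>C\ell$. The relevant integral of $|\hat H|^2$ is therefore at most
$$
Ch^4\Big\{\int_{|x-x_0|\le C\ell}|\psi_h*\gamma''|^2\,dx+\ell K^{-2}\Big\}.
$$
The intervals $|x-x_0|\le C\ell$ have bounded overlap. Summing over the squares gives (\ref{eq:b}) with $\Delta_k=\int_{-C}^C|\psi_{2^{-k}}*\gamma''|^2$. Indeed, $\sum_k|\hat\psi(2^{-k}\zeta)|^2\le C$, so Plancherel's theorem, applied to the restriction of $\gamma''$ to a bounded interval, gives $\sum_k\Delta_k\le C$. For $\alpha>2$, the H\"older continuity of $\gamma''$ gives $\Delta_k\le C2^{-ck}$. This establishes (\ref{eq:blocks}) and (\ref{eq:b}).

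\medskip\noindent
Step 4. Summation. For $q\le1$ we have $\min(x^2,\ve^2)\le\Psi_\ve(x)\le\ve^{2-q}|x|^q$. By subadditivity it suffices to add the values of $\sum_i\Psi_\ve(\theta_i)$ over all blocks. An $(N,E)$-block with $E\le ZN^{-a}$ contributes at most
\begin{equation}\label{eq:cost}
C\min_{q\in\{1/2,1\}}\ve^{2-q}E^{q/2}N^{1-q/2}\le CZ^{1-r}\ve^{2r}\,{\cal D}(N^{a+1}\ve^2/Z),
\end{equation}
where ${\cal D}(x)=\min(x^{3/4-r},x^{1/2-r})$. Since $1/2<r\le2/3$, the sum of ${\cal D}$ is bounded along any {\em lacunary} sequence, that is, one with boundedly many terms in each dyadic interval.

The low-frequency coefficients are bounded in $l_{1/2}$ and contribute $O(\ve^{3/2})=O(\ve^{2r})$. Blocks (i) have $Z\le C$. So do blocks (ii), since $EN^a=\ell^{3a}\delta^{1-2a}\le C\delta^{4-2a}$. For both types $N$ is lacunary in $j$, so they contribute $O(\ve^{2r})$ in total. The remaining blocks have
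$$
Z\le CL_j^aK^{-6}\quad\mbox{for (iii)},\qquad Z\le CL_j^{-a}b_{j,K}\quad\mbox{for (iv)}.
$$
Note that $a(1-r)=r$.

{\em Theorem \ref{th:one}.} Summing first over $K$, blocks (iv) contribute at most $C\ve^{2r}\sum_{j\le J}L_j^{-r}\le C\ve^{2r}$. For blocks (iii), use $q=1/2$ in (\ref{eq:cost}) and sum over $K$. Their contribution is at most
$$
C\ve^{3/2}\sum_{j\le J}\delta_j^{1/4}\ell_j^{-3/4}\le C\ve^{2r}\sum_{j\le J}2^{-(J-j)\{(3-a)/(4a)-3\beta/4\}}\le C\ve^{2r},
$$
because $(3-a)/(4a)\ge1/8>3\beta/4$. Theorem \ref{th:one} is proved.

{\em Theorem \ref{th:two}.} Now $L_j^r=j^\nu$ and $J\asymp\log(1/\ve)$. For blocks (iii), bound $L_j$ by $L_J$, and sum first over $j$ and then over $K$. They contribute $O(\ve^{2r}J^\nu)$. For blocks (iv) there are three cases.

\noindent
Case 1: $\alpha<2$. Summing first over $K$ gives $C\ve^{2r}\sum_{j\le J}j^{-1/2}\le C\ve^{2r}J^{1/2}$.

\noindent
Case 2: $\alpha>2$. Here $Z\le CK^{-c}$. Summing first over $j$ and then over $K$ gives $O(\ve^{2r})$.

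\noindent
Case 3: $\alpha=2$. The left-hand side of (\ref{eq:cost}) is subadditive in $E$, and the term $K^{-2}$ in (\ref{eq:b}) is handled as in Case 2. For the other term, replace $\Delta_k$ by $\sum_l2^{-|k-l|}\Delta_l$. The sequence stays summable, and consecutive terms now differ by a factor of at most two. We have $Z\asymp\Delta_k/j$ and $N=\ell_j4^k$. Hence the argument of
$$
{\cal D}_{jk}={\cal D}(j\ell_j^3\,64^k\ve^2/\Delta_k)
$$
is lacunary in $j$ for fixed $k$, and in $k$ for fixed $j$. The array $({\cal D}_{jk})$ therefore has bounded row and column sums. By H\"older's inequality,
$$
\sum_{j\le J}\sum_k\Big(\frac{\Delta_k}j\Big)^{1/3}{\cal D}_{jk}
\le\Big(\sum_{j\le J}\sum_kj^{-1/2}{\cal D}_{jk}\Big)^{2/3}\Big(\sum_{j\le J}\sum_k\Delta_k{\cal D}_{jk}\Big)^{1/3}\le CJ^{1/3}.
$$
The contribution is $O(\ve^{4/3}J^{1/3})$, and Theorem \ref{th:two} is proved.

\subsection{Proofs of Corollary \ref{cor} and Theorem \ref{th:three}}
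For the upper bound in Corollary \ref{cor}, take $\ve^2=C_5N^{-(a+1)}(\log N)^{\nu(a+1)}$. If $C_5$ is large, Theorem \ref{th:two} gives $I_\alpha(\ve)\le N\ve^2$ for large $N$. The minimizing index in (\ref{eq:ideal}) is then at most $N$, so $T_N\le N\ve^2$.

Conversely, suppose that $T_N=o\{N^{-a}(\log N)^{\nu(a+1)}\}$ for some frame. In (\ref{eq:ideal}) take $N=\lceil s\,\ve^{-2/(a+1)}\{\log(1/\ve)\}^\nu\rceil$, with any fixed $s>0$. This shows that the upper limit in Theorem \ref{th:two} is at most $s$, and hence zero, a contradiction.

The first and third statements of Theorem \ref{th:three} follow from the first part of Proposition \ref{prop}, the lower bounds of Theorems \ref{th:two} and \ref{th:one}, and the monotonicity of $I_\alpha$.

For the second statement, use the basis of Theorem \ref{th:two}. By the Kolmogorov--Tikhomirov bounds for H\"older balls, $\cE^\alpha$ has a $u$-net in $L^2$ of log-cardinality $O(u^{-2/\alpha})$. To obtain it, approximate each $g$ uniformly within $cu$, and each $\gamma$ and rotation angle within $cu^2$. Least squares over such a net, with $u^2=n^{-\alpha/(\alpha+1)}$, has risk $O(u^2+u^{-2/\alpha}/n)=O(\psi_n)$. The second part of Proposition \ref{prop} turns it into a testimator with risk $O(\psi_n)$.

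Finally, let $\Lambda$ index the frame elements of level at most $\log_2n$, including the low-frequency ones, whose centres lie within distance $n$ of the origin. Then $\log|\Lambda|\asymp\log n$. By the energy bound in Step 1 and the rapid spatial decay implied by (\ref{eq:window}), the coefficients outside $\Lambda$ have energy $O(1/n)$. The third part of Proposition \ref{prop} and Theorem \ref{th:two} now give the risk bound $O\{(n^{-1}\log n)^r(\log n)^\nu\}$, which finishes the proof.

\end{document}
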